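\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\bG}{\mathbb G}
\newcommand{\p}{\partial}
\newcommand{\nh}{\nabla_H}
\newcommand{\sul}{\Delta_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\sij}{\sum_{i,j=1}^m}

\begin{document}

\title[Sharp global second derivative estimates]{Sharp global second derivative estimates in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om$ be any bounded $C^{1,1}$ open set in a Carnot group of step two. We prove that the solution of $-\sul u=f\in L^2(\Om)$ which vanishes on $\p\Om$ has all its second horizontal derivatives in $L^2(\Om)$. Nothing is assumed about the characteristic points of $\p\Om$, its curvature, or the convexity of $u$. We find the exact range of $p$ for the corresponding $L^p$ estimate, and show that in every group of higher step it fails on some smooth domain. On convex subsets of the Heisenberg group $\Hn$ we obtain, with the best constant,
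\[
\sum_{i,j=1}^{2n}\int_\Om (X_iX_ju)^2\,dg\ \le\ \Big(1+\frac2n\Big)\int_\Om(\sul u)^2\,dg .
\]
\end{abstract}

\maketitle

\section{\textbf{Introduction and statement of the results}}

This paper concerns the global inequality
\begin{equation}\label{CZ}
\|X^2u\|_{L^p(\Om)}\ \le\ C\,\|\sul u\|_{L^p(\Om)},\qquad u=0\ \text{ on }\p\Om,
\end{equation}
in a bounded open subset $\Om$ of a Carnot group $\bG$. Here $X_1,\dots,X_m$ is an orthonormal basis of the first layer of the Lie algebra, $\sul=\sum_iX_i^2$, and $X^2u=[X_iX_ju]$. If $\nabla_H^2u$ denotes the symmetric part of this matrix, then
\begin{equation}\label{sym}
|X^2u|^2=|\nabla_H^2u|^2+\frac14\sij([X_i,X_j]u)^2 .
\end{equation}

In Euclidean space \eqref{CZ} holds on $C^{1,1}$ domains for all $1<p<\infty$. On convex domains it holds with $p=2$ and $C=1$, see Kadlec \cite{Ka} and Grisvard \cite{Gr}. In a Carnot group, \eqref{CZ} was proved for compactly supported functions by Folland \cite{F}. For such functions and $p=2$, Domokos and Manfredi \cite{DM} found the best constant in $\Hn$, and Chanillo and Manfredi \cite{CM} treated CR manifolds.

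At the boundary the difficulty comes from the characteristic points, where all the $X_i$ are tangent to $\p\Om$. Away from them there is an extensive theory, due to Kohn and Nirenberg \cite{KN}, Jerison \cite{J1}, Banerjee, Garofalo and Munive \cite{BGM1}, \cite{BGM2}, Street \cite{Str1}, \cite{Str2} and others. Jerison \cite{J2} studied isolated characteristic points in $\Hn$, and showed that solutions may be no better than H\"older continuous there, even if the boundary is analytic. Abedin and Tralli \cite{AT} have recently obtained a pointwise second order expansion at the characteristic point of the half-space $\{t>0\}$.

The closest earlier work is that of Garofalo \cite{G}. His Theorem 1.8 states that in a group of step two
\begin{equation}\label{Gar}
\sij\int_\Om([X_i,X_j]u)^2\,dg\ \le\ C\int_\Om(\sul u)^2\,dg
\end{equation}
under the following hypotheses. The set $\Om$ is $C^2$, is starlike in a quantitative sense, and its boundary has bounded horizontal mean curvature. The function $u$ vanishes on $\p\Om$, is regular up to the boundary, and is $H_2$-convex, that is, $\sul u\ge|\nabla^2_Hu|$. We remove the starlikeness, the curvature bound, the a priori regularity and the convexity, and we estimate all second derivatives.

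Let $S^1_0(\Om)$ be the closure of $C_0^\infty(\Om)$ in the norm $\|\nh u\|_2$. For $f\in L^2(\Om)$ let $Gf\in S_0^1(\Om)$ be the weak solution of $-\sul u=f$. The Green operator $G$ is bounded on every $L^p(\Om)$. If $\bG$ has step two, with Lie algebra $V_1\oplus V_2$, each $\lambda\in V_2^*$ defines a skew form $\omega_\lambda(x,x')=\lambda([x,x'])$ on $V_1$. We set
\[
2n=\min_{\lambda\ne0}\ \operatorname{rank}\omega_\lambda,\qquad p_{\bG}=\max\Big\{2,\ 1+\frac n2\Big\}.
\]
In $\Hn$, and in every group of Heisenberg type, $2n=m$. In the free groups of step two, $n=1$.

\begin{thrm}\label{T:main}
Let $\bG$ be a Carnot group of step two, and let $\Om\subset\bG$ be a bounded open set of class $C^{1,1}$. There exists $\eps>0$ such that, for $1<p<2+\eps$ and every $f\in L^p(\Om)$, the function $u=Gf$ satisfies
\[
\|X^2u\|_{L^p(\Om)}\ \le\ C(\bG,\Om,p)\,\|f\|_{L^p(\Om)} .
\]
If $\Om$ is of class $C^2$, the same holds for $1<p<p_{\bG}+\eps$.
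\end{thrm}

In particular, \eqref{Gar} holds on every bounded $C^{1,1}$ open set for all $u\in C^2(\overline\Om)$ vanishing on $\p\Om$. The next result shows that the two ranges of exponents, the regularity of the boundary and the restriction on the step are all optimal.

\begin{thrm}\label{T:sharp}
\begin{itemize}
\item[(i)] If $\bG$ has step two and $p>p_{\bG}$, there is a bounded $C^\infty$ domain in which $X^2(G1)\notin L^p$.
\item[(ii)] If $\bG$ has step two and $p>2$, there is a bounded $C^{1,1}$ domain in which $X^2(G1)\notin L^p$.
\item[(iii)] If $\bG$ has step at least three, there is a bounded $C^\infty$ domain on which \eqref{CZ} fails for every $1<p<\infty$, even among functions in $C^\infty(\overline\Om)$. If $\bG$ has step two, there is such a domain of class $C^{1,\alpha}$ for each $0<\alpha<1$.
\end{itemize}
\end{thrm}

Thus, in a non-Abelian Carnot group and for $1<p<\infty$, the operator $X^2G$ is bounded on $L^p$ for all smooth bounded domains if and only if the step is two and $p\le p_{\bG}$.

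It was left open in \cite{G} whether the integral identities of that paper can yield sharp constants. On convex sets they do, once they are combined with a heat flow. Convexity is meant in the ordinary sense in exponential coordinates. In step two this notion is invariant under translations and dilations, and the gauge balls are convex.

\begin{thrm}\label{T:convex}
Let $\Om$ be a bounded convex open set in a Carnot group $\bG$ of step two. Put $\kappa=2/n$ if $\bG$ is of Heisenberg type, and $\kappa=2$ otherwise. For $f\in L^2(\Om)$ and $u=Gf$ one has
\begin{equation}\label{kadlec}
\sij\int_\Om([X_i,X_j]u)^2\le\kappa\int_\Om f^2,\qquad \int_\Om|X^2u|^2\le(1+\kappa)\int_\Om f^2 .
\end{equation}
If $\bG$ is of Heisenberg type, or if $n=1$, both constants are optimal for every nonempty $\Om$.
\end{thrm}

In $\Hn$ these are the constants found in \cite{DM} for compactly supported functions. We do not determine the best constants in the remaining groups of step two.

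Section \ref{S:prelim} collects the background. Section \ref{S:RH} contains the main step, a higher integrability estimate for harmonic functions near an arbitrary boundary point. Theorems \ref{T:main} and \ref{T:convex} are proved in Section \ref{S:est}. The examples which show their optimality are in Section \ref{S:ex}.

\section{\textbf{Preliminaries}}\label{S:prelim}

We identify $\bG$ with its Lie algebra through the exponential map, and the elements of the algebra with left-invariant vector fields. Except in the proof of Theorem \ref{T:sharp}(iii) the step is two, so that
\[
(x,t)(x',t')=\big(x+x',\,t+t'+\tfrac12[x,x']\big).
\]
A vector of $V_2$ acts as a derivative in $t$ with constant coefficients. The left- and right-invariant fields which equal $e_i\in V_1$ at the identity $e$ are
\begin{equation}\label{fields}
X_i=\p_{x_i}+\tfrac12[x,e_i],\qquad \widetilde X_i=X_i-[x,e_i].
\end{equation}
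We write $\delta_r$ for the dilations, $d$ for the Carnot--Carath\'eodory distance, $B(g,r)$ for its balls, and $B_r=B(e,r)$. One has $|B(g,r)|=cr^Q$, where $Q\ge4$, and $d(e,\exp T)\le C|T|^{1/2}$ for $T\in V_2$. Euclidean derivatives are denoted by $D$. Harmonic, subharmonic and superharmonic refer to $\sul$.

We use the following standard facts, see \cite{F}, \cite{CDG}, \cite{BLU}.

\smallskip
(P1) If $h$ is harmonic in $B(g,r)$, then $|X_{i_1}\cdots X_{i_k}h(g)|\le C_kr^{-k}\sup|h|$. For smooth $u$ and $1<p<\infty$,
\[
\|X^2u\|_{L^p(B(g,r))}\le C\big(\|\sul u\|_{L^p(B(g,2r))}+r^{-2}\|u\|_{L^p(B(g,2r))}\big).
\]

(P2) If $v\ge0$ is continuous and subharmonic in $B(g,2r)$, then for every $s>0$ one has $\sup_{B(g,r)}v^s\le C_sr^{-Q}\int_{B(g,2r)}v^s$.

(P3) Nonnegative harmonic functions satisfy the Harnack inequality. If $v\ge0$ is continuous and superharmonic in $B(g,4r)$, and $v\ge1$ on a ball of radius $\theta r$ contained in $B(g,2r)$, then $v\ge c(\theta)>0$ in $B(g,2r)$.

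(P4) The kernel of $G$ is symmetric, and $0\le G(g,g')\le Cd(g,g')^{2-Q}$. Suppose that every small ball $B(g_0,r)$ with $g_0\in\p\Om$ contains a ball of radius $cr$ disjoint from $\Om$. Then $G(\cdot,g')$, and $Gf$ for bounded $f$, vanish continuously on $\p\Om$.
\smallskip

Now fix a bounded $C^{1,1}$ open set $\Om=\{\phi>0\}$. We take $\phi\in C^{1,1}(\bG)$ equal to a negative constant outside a compact set, with $D\phi\ne0$ where $\phi=0$. If $\Om$ is $C^2$ we take $\phi\in C^2$. The positive constants $c,C$ may depend on $\bG$, $\phi$ and the exponents. Put
\[
d_\Om(g)=d(g,\p\Om),\qquad \rho=\big(|\phi|+|\nh\phi|^2\big)^{1/2}.
\]
The function $\rho$ measures the scale below which the boundary looks non-characteristic. Since $|\nh\rho^2|\le C|\nh\phi|\le C\rho$, it is Lipschitz with respect to $d$. By compactness there is $r_1>0$ such that
\begin{equation}\label{transv}
\rho(g_0)\le r_1\ \Longrightarrow\ T\phi\ge c\ \text{ in }B(g_0,r_1)\ \text{ for some unit vector }T\in V_2 .
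\end{equation}
Moving in the direction $-T$ shows that $d_\Om\le C\rho$ in $\Om$.

For a ball $B$, let $\cA(B)$ be the class of continuous functions on $B$ which are harmonic in $B\cap\Om$ and vanish in $B\setminus\Om$. If $h\in\cA(B)$, then $|h|$ is subharmonic in $B$. Caccioppoli's inequality, applied to $(|h|-\eps)_+$, shows that $\eta|h|\in S^1_0(\Om\cap B)$ for $\eta\in C_0^\infty(B)$. The following lemma is known, see \cite{CG}, \cite{MM}, and its proof is short.

\begin{lemma}\label{L:holder}
The hypothesis in {\rm(P4)} holds. Moreover, there is $\alpha>0$ such that, for $g\in\Om$, $0<R\le\operatorname{diam}\Om$ and $h\in\cA(B(g,R))$,
\[
|h(g)|\le C\,(d_\Om(g)/R)^\alpha\sup_{B(g,R)}|h| .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $g_0\in\p\Om$, put $\rho_0=|\nh\phi(g_0)|$, and let $r$ be small. If $\rho_0\ge Kr$, with $K$ a large constant, move from $g_0$ a distance $r/2$ along the horizontal line with direction $-\nh\phi(g_0)$. Otherwise move to $g_0\exp(-cr^2T)$, with $T$ as in \eqref{transv}. In both cases we reach a point $g_1$ with $d(g_0,g_1)\le r/2$ and $\phi(g_1)\le-cr(\rho_0+r)$. Since $|\nh\phi|\le C(\rho_0+r)$ in $B(g_0,r)$, a ball $B(g_1,cr)$ misses $\Om$.

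Applying (P3) to $\sup_{B(g_0,4r)}|h|-|h|$ gives $\sup_{B(g_0,r)}|h|\le(1-c)\sup_{B(g_0,4r)}|h|$. We iterate this at a boundary point nearest to $g$.
\end{proof}

\section{\textbf{A reverse H\"older type inequality}}\label{S:RH}

Throughout this section either $p_0=2$, or $\Om$ is of class $C^2$ and $p_0=1+n/2$. Our aim is the following estimate.

\begin{prop}\label{P:RH}
There is $q>p_0$ such that, for $g\in\Om$, $0<R\le\operatorname{diam}\Om$ and $h\in\cA(B(g,2R))$,
\[
\Big(R^{-Q}\int_{\Om\cap B(g,R)}|X^2h|^q\Big)^{1/q}\le CR^{-2}\sup_{B(g,2R)}|h| .
\]
\end{prop}

We begin with scales smaller than $\rho$, where every exponent is allowed. The next lemma is close to the non-characteristic estimates in \cite{BGM1}. We give a direct proof because its uniformity is essential.

\begin{lemma}\label{L:nonchar}
There is $c_0>0$ such that, for $1\le q<\infty$, $g\in\Om$, $0<r\le c_0\rho(g)$ and $h\in\cA(B(g,r))$,
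\[
\int_{\Om\cap B(g,r/1000)}|X^2h|^q\le C_q\,r^{Q-2q}\sup_{B(g,r)}|h|^q .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
If $d_\Om(g)\ge r/500$ we use (P1). Otherwise let $g_0\in\p\Om$ be nearest to $g$. For small $c_0$ we have $|\nh\phi(g_0)|\ge\rho(g)/2$. Rescale $B(g_0,r/2)$ to $B_1$, and use the defining function $\psi=2\phi(g_0\delta_{r/2}\,\cdot)/(r|\nh\phi(g_0)|)$. Then
\[
\psi(e)=0,\qquad \tfrac12\le|\nh\psi|\le2\ \text{ in }B_1,\qquad \|\psi\|_{C^{1,1}(B_1)}\le C .
\]
These bounds give $|\{0<\psi<s\}\cap B_{1/2}|\le Cs$, and so $\int_{\Om\cap B_{1/2}}\psi^{-1/2}\le C$. It therefore suffices to prove that, for $|h|\le1$ and every $0<\eta<1$,
\begin{equation}\label{ptwise}
|X^2h|\le C_\eta\,d_\Om^{-\eta}\quad\text{in }\Om\cap B_{1/64}.
\end{equation}

\emph{Step 1: a barrier.} Let $s\le1$, and let $v$ be continuous and subharmonic in $B_s$, with $0\le v\le M$ and $v=0$ outside $\Om$. Then
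\begin{equation}\label{barrier}
v\le CM\psi_+/s\quad\text{in }B_{s/2}.
\end{equation}
By scaling we may take $s=M=1$. Let $\chi\ge0$ be smooth, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_{3/4}$. For large $K$ we have $\sul(1-e^{-K\psi})\le-c$ a.e. in $\Om\cap B_1$. Hence $A(1-e^{-K\psi})+\chi$ is superharmonic there for large $A$, and the maximum principle gives \eqref{barrier}.

In particular $|h|\le C\psi_+$ in $B_{1/2}$. By (P1) in the balls $B(g,c\psi(g))$, we obtain $|Dh|\le C/\psi$ in $\Om\cap B_{1/3}$.

\emph{Step 2: the full gradient is bounded.} For a unit vector $Z$ of the Lie algebra and small $\tau>0$, put
\[
\cD_\tau h(g)=\tau^{-1}\big(h(\exp(\tau Z)g)-h(g)\big).
\]
This function is harmonic where both $g$ and $\exp(\tau Z)g$ lie in $\Om$. At all other points of $B_{1/4}$, the bound $|h|\le C\psi_+$ gives $|\cD_\tau h|\le C_1|\cD_\tau\psi|$. Consequently, in any ball contained in $B_{1/4}$ on which $C_1|\cD_\tau\psi|\le b$, the function $(|\cD_\tau h|-b)_+$ is subharmonic and vanishes outside $\Om$.

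In $B_{1/4}$ we can take $b=C$. By Step 1, $|\cD_\tau h|\le C/\psi$ where $\psi\ge C\tau$, and $|\cD_\tau h|\le C$ elsewhere. Thus $\int_{B_{1/4}}|\cD_\tau h|^{1/2}\le C$. Now (P2) with $s=1/2$ yields $|\cD_\tau h|\le C$ in $B_{1/8}$. Hence $|Dh|\le C$ in $\Om\cap B_{1/8}$.

\emph{Step 3: tangential derivatives.} Fix $g\in\Om\cap B_{1/64}$, and put $r'=d_\Om(g)$. A left translation moves a boundary point nearest to $g$ to $e$, and the preceding bounds persist in $B_{3/32}$. Rotate the basis of $V_1$ so that $X_j\psi(e)=0$ for $j\ge2$, and take $Z=e_j$ with $j\ge2$.

For $\tau\le s\le1/16$ we have $|\cD_\tau\psi|\le Cs$ in $B_s$. Put $M(s)=\sup_{B_s}|\cD_\tau h|$. Applying \eqref{barrier} to $(|\cD_\tau h|-Cs)_+$, we find
\[
M(\theta s)\le C\theta M(s)+Cs,\qquad 0<\theta\le\tfrac12 .
\]
Choose $\theta$ with $C\theta\le\theta^{1-\eta}/2$, iterate from $s=1/16$, and let $\tau\to0$. This gives $|\widetilde X_jh|\le C_\eta s^{1-\eta}$ in $\Om\cap B_s$.

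The functions $\widetilde X_jh$ and $Th$, $T\in V_2$, are harmonic in $B(g,r')\subset B_{2r'}$. By (P1), $|X_i\widetilde X_jh(g)|\le C_\eta r'^{-\eta}$ and $|X_iTh(g)|\le C|T|/r'$. Since $|x(g)|\le r'$ and $Dh$ is bounded, \eqref{fields} gives $|X_iX_jh(g)|\le C_\eta r'^{-\eta}$ for all $i$ and all $j\ge2$. The remaining entries are $X_jX_1h=X_1X_jh-[X_1,X_j]h$ and $X_1^2h=-\sum_{j\ge2}X_j^2h$. This proves \eqref{ptwise}.
\end{proof}

Next we show that $h$ is small where $\rho$ is small. When $p_0=1+n/2$ this rests on a quantitative form of Balogh's bound for the size of the characteristic set \cite{Ba}. When $p_0=2$ we use one-sided translations, as Savar\'e \cite{Sa} does in Euclidean Lipschitz domains. Translations alone miss the required estimate by a logarithm. We therefore apply them in a larger domain, and gain a power on returning to $\Om$.

\begin{lemma}\label{L:char}
There are $R_0,\gamma>0$ with the following property. Let $g_0\in\Om$, $\rho(g_0)\le R\le R_0$, and let $h\in\cA(B(g_0,4R))$ satisfy $|h|\le1$. For $0<\eps<1$ put $E_\eps=\{g\in\Om\cap B(g_0,R):\rho(g)<\eps R\}$. Then
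\[
\int_{E_\eps}|h|^{p_0}\le C\eps^{2p_0+\gamma}R^Q .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
Replace $\phi$ by $R^{-2}\phi(g_0\delta_R\,\cdot)$, and rescale $h$ and $\Om$ accordingly. The Lipschitz constant of $\rho$ is unchanged, and we are reduced to $g_0=e$, $R=1$. Put
\[
\phi'=\phi+|\nh\phi|^2,\qquad \Om'=\{\phi'>0\}\supset\Om .
\]
Note that $\phi'=\rho^2$ in $\Om$. If $R_0$ is small, \eqref{transv} provides a unit vector $T\in V_2$ such that
\begin{equation}\label{mono}
c\le T\phi\le C,\qquad T\phi'\ge c,\qquad |T\nh\phi|\le C,\qquad |\nh\phi'|\le C|\nh\phi|
\end{equation}
a.e. in a fixed large ball, which contains all the points used below.

\smallskip
\emph{The case $p_0=1+n/2$.} Let $A=X^2\phi(e)$. Then $|A|\le C$ and $A-A^T=\omega_\lambda$ with $|\lambda|\ge c$. Such matrices form a compact set, and each of them has rank at least $n$. Hence $A$ has an $n\times n$ minor, with rows $I$ and columns $J$, of absolute value at least $c$.

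The original defining function is $C^2$. So, uniformly on bounded sets as $R_0\to0$,
\[
\p_{x_i}X_j\phi=A_{ij}+o(1),\qquad TX_j\phi=o(1),
\]
while $|\p_{x_i}\phi|\le C$ and $T\phi\ge c$. Take a box containing $B_1$, and freeze all the coordinates except $x_i$, $i\in I$, and the one in the direction $T$. For small $R_0$, the map $F=((X_j\phi)_{j\in J},\phi)$ satisfies $|F(z)-F(z')|\ge c|z-z'|$ on each such slice. It sends $E_\eps$ into $[-\eps,\eps]^n\times[0,\eps^2]$. Fubini's theorem gives $|E_\eps|\le C\eps^{n+2}=C\eps^{2p_0}$. By Lemma \ref{L:holder} and $d_\Om\le C\rho$, we have $|h|\le C\eps^\alpha$ on $E_\eps$. The conclusion follows.

\smallskip
\emph{The case $p_0=2$.} Let $v$ minimize $\int_{B_3}|\nh v|^2$ in $|h|+S_0^1(\Om'\cap B_3)$. Then $v$ is harmonic in $\Om'\cap B_3$ and vanishes in $B_3\setminus\Om'$. Since $|h|$ is subharmonic, $|h|\le v\le1$. By minimality and Caccioppoli's inequality, $\|\nh v\|_{L^2(B_3)}\le C$. We shall prove that, for some $\gamma>0$,
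\begin{align}
\|v\|_{L^2(E_\eps)}&\le C\eps^2\log^2(2/\eps),\label{log}\\
|h|&\le C\rho^\gamma v\quad\text{in }\Om\cap B_1 .\label{gain}
\end{align}
Together they give $\int_{E_\eps}h^2\le C\eps^{4+\gamma}$, as required.

\emph{Proof of \eqref{log}.} Take $\eta\in C_0^\infty(B_2)$ with $\eta=1$ in $B_1$, and let $w=\eta v$. Then $w\in S^1_0(\Om'\cap B_2)$, and $-\sul w=f$ in $\Om'$ with $\|f\|_2\le C$. Put $w_\tau(g)=w(g\exp(-\tau T))$. Since $T\phi'>0$, we have $w_\tau\in S_0^1(\Om')$ for $0<\tau\le1$. Since $T$ is central, $\|\nh w_\tau\|_2=\|\nh w\|_2$. Therefore
\[
\|\nh(w-w_\tau)\|_2^2=2\int\langle\nh w,\nh(w-w_\tau)\rangle=2\int f\,(w-w_\tau)\le C\|w-w_\tau\|_2 .
\]
Translating along a horizontal curve from $e$ to $\exp(-\tau T)$ gives $\|\zeta-\zeta_\tau\|_2\le C\sqrt\tau\,\|\nh\zeta\|_2$ for every $\zeta$ with $\zeta,\nh\zeta\in L^2(\bG)$. We take $\zeta=w-w_\tau$, and set $\mu(\tau)=\|w-w_\tau\|_2/\tau$. Then
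\[
\|w-2w_\tau+w_{2\tau}\|_2\le C\tau\sqrt{\mu(\tau)} .
\]
As $2(w-w_\tau)=(w-w_{2\tau})+(w-2w_\tau+w_{2\tau})$, we obtain $\mu(\tau)\le\mu(2\tau)+C\sqrt{\mu(\tau)}$. This implies $\sqrt{\mu(\tau)}\le\sqrt{\mu(2\tau)}+C$. Since $\mu(1)\le C$, it follows that $\mu(2^{-k})\le Ck^2$ for $k\ge1$.

On $E_\eps$ we have $\phi'<\eps^2$, so by \eqref{mono} $w_\tau=0$ there when $C\eps^2\le\tau\le1$. For small $\eps$, a dyadic $\tau$ comparable to $\eps^2$ now gives \eqref{log}. For the other values of $\eps$ it is trivial.

\emph{Proof of \eqref{gain}.} We claim that there are $A>1$, $0<\theta<1$ and $0<r_0<1/A$ such that, for $g\in\Om\cap B_2$ with $r=\rho(g)\le r_0$, and for $M\ge0$,
\begin{equation}\label{claim}
|h|\le Mv\ \text{ in }\Om\cap B(g,Ar)\quad\Longrightarrow\quad |h(g)|\le\theta Mv(g).
\end{equation}

We first join $g$ to the exterior of $\Om$ by a path well inside $\Om'$. Since $\phi'(g)=r^2$ and $|\nh\phi'|\le Cr$ in $B(g,r)$, we have $\phi'\ge r^2/2$ in a ball $B(g,c_1r)$. This ball contains a segment from $g$ in the direction $T$, along which $\phi$ increases by at least $cr^2$. Hence it contains a point $g_1$ with $|\nh\phi(g_1)|\ge c_2r$.

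Follow the line $g_1\exp(-\tau T)$, $\tau\ge0$, up to the first point $g_2$ where $\phi\le-c_2^2r^2/8$. By \eqref{mono} it is reached for some $\tau\le Cr^2$. If $r_0$ is small, then $|\nh\phi|\ge c_2r/2$ on this segment. So either $g_2=g_1$, or $\phi'\ge c_2^2r^2/8$ on the segment.

Consider the path made of a geodesic from $g$ to $g_1$ followed by this segment. On it $\phi'\ge cr^2$, and within distance $r$ of it $|\nh\phi|+|\nh\phi'|\le Cr$. We can therefore choose on the path a bounded number of points, starting at $g$ and ending at $g_2$, with consecutive distances less than $c_3r$, so that the following holds. The balls of radius $4c_3r$ around these points lie in $\Om'\cap B(g,Ar)$, for a fixed $A$, and $B(g_2,c_3r)$ is disjoint from $\Om$.

By the Harnack inequality along this chain, $v\ge cv(g)$ in $B(g_2,c_3r)$. The function $Mv-|h|$ is nonnegative and superharmonic in $\Om'\cap B(g,Ar)$, and it equals $Mv$ in $B(g_2,c_3r)$. Applying (P3) backwards along the chain gives $Mv(g)-|h(g)|\ge cMv(g)$. This is \eqref{claim}.

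Let $\Lambda$ be the Lipschitz constant of $\rho$, and put $N=\max\{1+A+A\Lambda,\,2/r_0\}$. For $g'\in B(g,A\rho(g))$ and $k\ge0$,
\[
d(e,g')+N^k\rho(g')\le d(e,g)+N^{k+1}\rho(g).
\]
Starting from $|h|\le v$, induction and \eqref{claim} show that $|h(g)|\le\theta^kv(g)$ whenever $g\in\Om$ and $d(e,g)+N^k\rho(g)<2$. This proves \eqref{gain} with $\gamma=\log(1/\theta)/\log N$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:RH}}]
Fix $p_0<q<p_0+\gamma/2$. By a covering argument it is enough to take $R\le R_0$ and $h\in\cA(B(g,5R))$ with $|h|\le1$, and to bound the integral over $B(g,R/4)$.

The function $\min\{\rho,R\}$ is Lipschitz and positive in $\Om$. So we can cover $\Om\cap B(g,R/4)$ by balls $B(g_j,r_j/1000)$, with centers in this set and $r_j=c\min\{\rho(g_j),R\}$, such that the balls $B(g_j,2r_j)$ lie in $B(g,R/2)$ and have bounded overlap. Lemma \ref{L:nonchar} and (P2) give
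\[
\int_{\Om\cap B(g,R/4)}|X^2h|^q\le C\int_{\Om\cap B(g,R/2)}|h|^q\min\{\rho,R\}^{-2q}.
\]
The region $\rho\ge R/2$ contributes at most $CR^{Q-2q}$. If the remaining region is nonempty, we apply Lemma \ref{L:char} with $g_0$ in it. Since $|h|^q\le|h|^{p_0}$, the set where $2^{-k-1}R\le\rho<2^{-k}R$ contributes at most $C2^{k(2q-2p_0-\gamma)}R^{Q-2q}$. These terms are summable.
\end{proof}

\section{\textbf{Global second derivative estimates}}\label{S:est}

The passage from Proposition \ref{P:RH} to an $L^p$ bound is in the spirit of Shen \cite{Sh}. In our situation it needs only the maximal theorem.

\begin{proof}[\textbf{Proof of Theorem \ref{T:main}}]
Let $q$ be as in Proposition \ref{P:RH}. We prove the estimate for all $1<p<q$, and by density we may assume $f\in C_0^\infty(\Om)$.

Cover $\Om$ by Whitney balls $U_j=B(g_j,r_j)$, $r_j=d_\Om(g_j)/20$, such that the concentric balls $8U_j$ have bounded overlap. A partition of unity gives a finite sum $f=\sum f_j$, with $f_j\in C_0^\infty(U_j)$ and $\sum|f_j|=|f|$. By (P1) and (P4),
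\[
\|X^2Gf_j\|_{L^p(4U_j)}\le C\big(\|f_j\|_p+r_j^{-2}\|Gf_j\|_{L^p(8U_j)}\big)\le C\|f_j\|_p .
\]
Hence $\sum_j\mathbf 1_{4U_j}|X^2Gf_j|$ has $L^p$ norm at most $C\|f\|_p$. If $g\notin4U_j$ and $g'\in U_j$, then $d(g,g')\ge d_\Om(g')/7$. So the remaining terms are bounded by
\[
\mathcal Kf(g)=\int_{\{g'\in\Om:\ d(g,g')\ge d_\Om(g')/7\}}|X_g^2G(g,g')|\,|f(g')|\,dg' .
\]

Lemma \ref{L:holder}, applied to $G(g,\cdot)$ in $B(g',d(g,g')/2)$, gives
\[
G(g,g')\le C\,d_\Om(g')^\alpha\,d(g,g')^{2-Q-\alpha}.
\]
Fix $g'$. For $k\ge0$ let $R_k=2^kd_\Om(g')/7$ and $A_k=\{g\in\Om:R_k\le d(g,g')<2R_k\}$. Cover $A_k$ by a bounded number of balls of radius $R_k/4$ centered in $A_k$, and apply Proposition \ref{P:RH} to $G(\cdot,g')$ in each of them. We obtain
\[
\Big(R_k^{-Q}\int_{A_k}|X^2_gG(g,g')|^q\,dg\Big)^{1/q}\le C2^{-k\alpha}R_k^{-Q}.
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator for $d$, and let $\zeta\ge0$. H\"older's inequality on each $A_k$ and summation in $k$ yield
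\[
\int_\Om\zeta\,\mathcal Kf\le C\int_\Om|f|\,\big(\mathcal M(\zeta^{q'})\big)^{1/q'}\le C\|f\|_p\|\zeta\|_{p'},
\]
because $p'>q'$. Thus $\|\mathcal Kf\|_p\le C\|f\|_p$, which completes the proof.
\end{proof}

We turn to convex sets. Part (a) of the next lemma comes from the identity in \cite[Theorem 1.1]{G}. Part (b) is its counterpart for mixed horizontal and central derivatives.

\begin{lemma}\label{L:reilly}
Let $\Om$ be smooth, bounded and convex, and let $u\in C^\infty(\overline\Om)$ vanish on $\p\Om$.
\begin{itemize}
\item[(a)] One has $\|X^2u\|_2^2\le\|\sul u\|_2^2+\sum_{i,j}\|[X_i,X_j]u\|_2^2$, with equality if $u$ has compact support.
\item[(b)] Let $T_1,\dots,T_l\in V_2$. Let $\Phi(\lambda,\xi)=\sum_{a,i}\Phi_{ai}\lambda_a\xi_i$ be a bilinear map from $\R^l\times\R^m$ to a Euclidean space, such that $|\Phi(\lambda,\xi)|=|\lambda||\xi|$. Put $\mathcal Bu=\sum_{a,i}\Phi_{ai}T_aX_iu$ and $S=\sum_aT_a^2$. Then
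\[
\|\mathcal Bu\|_2^2\le\int_\Om Su\ \sul u .
\]
\end{itemize}
\end{lemma}

\begin{proof}[\textbf{Proof}]
Take $\phi$ smooth. On $\p\Om$ write $\nu=D\phi$, $Du=\beta\nu$ and $d\mu=d\sigma/|D\phi|$, with $d\sigma$ the Euclidean surface measure. On tangent vectors $D^2u=\beta D^2\phi$, and $D^2\phi\le0$ by convexity. So at each boundary point there are finitely many covectors $\xi$, and a covector $\zeta$, such that
\begin{equation}\label{bdry}
D^2u=-\beta\sum_\xi\xi\otimes\xi+\nu\otimes\zeta+\zeta\otimes\nu .
\end{equation}

Let $Y,Z$ be left-invariant fields, and $W=[Y,Z]$. Their integral curves are straight lines, so $\frac12(YZ+ZY)u=D^2u(Y,Z)$. Consider
\[
F=(Yu\,Z^2u-Zu\,ZYu+Wu\,Zu)\,Y+(Zu\,Y^2u-Yu\,YZu-Wu\,Yu)\,Z .
\]
Since $W$ is central, the third order terms in $\operatorname{div}F$ cancel, and
\[
\tfrac12\operatorname{div}F=Y^2u\,Z^2u-D^2u(Y,Z)^2+\tfrac34(Wu)^2 .
\]
On $\p\Om$ we have $\nu(F)=\beta D^2u(V,V)$, where $V=\nu(Y)Z-\nu(Z)Y$ is tangent. As $\nu$ points inward, the divergence theorem gives
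\begin{multline}\label{pair}
\int_\Om\Big\{Y^2u\,Z^2u-D^2u(Y,Z)^2+\tfrac34(Wu)^2\Big\}\\
=\frac12\int_{\p\Om}\beta^2\sum_\xi\big(\nu(Y)\xi(Z)-\nu(Z)\xi(Y)\big)^2d\mu .
\end{multline}
Summing over $Y=X_i$, $Z=X_j$, and using \eqref{sym}, we obtain (a).

For (b), put $K^{ab}_{ij}=\langle\Phi_{ai},\Phi_{bj}\rangle-\delta_{ab}\delta_{ij}$. The hypothesis on $\Phi$ implies that $K$ is skew in $(a,b)$ and in $(i,j)$. Hence
\[
|\mathcal Bu|^2-\sum_{a,i}(T_aX_iu)^2=\sum K^{ab}_{ij}\,T_a(X_iu\ T_bX_ju).
\]
For a covector $\xi$ write $\xi'=(\xi(T_a))_a$ and $\xi''=(\xi(X_i))_i$. By the divergence theorem, \eqref{bdry} and skew-symmetry, the integral of the right-hand side equals
\[
\int_{\p\Om}\beta^2\sum_\xi\Big\{\langle\Phi(\nu',\nu''),\Phi(\xi',\xi'')\rangle-\langle\nu',\xi'\rangle\langle\nu'',\xi''\rangle\Big\}d\mu .
\]
Subtract this from the sum of \eqref{pair} over $Y=T_a$, $Z=X_i$. We find that $\int_\Om(Su\,\sul u-|\mathcal Bu|^2)$ equals
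\[
\int_{\p\Om}\beta^2\sum_\xi\Big\{\tfrac12|\nu'|^2|\xi''|^2+\tfrac12|\xi'|^2|\nu''|^2-\langle\Phi(\nu',\nu''),\Phi(\xi',\xi'')\rangle\Big\}d\mu .
\]
The last scalar product is at most $|\nu'||\nu''||\xi'||\xi''|$, so the integrand is nonnegative.
\end{proof}

\begin{proof}[\textbf{Proof of the inequalities in Theorem \ref{T:convex}}]
Assume first that $\Om$ is smooth. Let $(J_{ij})$ be a skew matrix and $T=\sum J_{ij}X_iX_j\in V_2$. For $v,w\in C^\infty(\overline\Om)$ with $w=0$ on $\p\Om$, two integrations by parts give
\begin{equation}\label{form}
\int_\Om v\,Tw=-\int_\Om w\,Tv=\sum_{i,j}J_{ij}\int_\Om X_iw\,X_jv .
\end{equation}
We choose vectors $T_a$ spanning $V_2$, a map $\Phi$ as in Lemma \ref{L:reilly}, and constants with $k_1k_2^2=\kappa$, such that for all such $w$ and all smooth $u$
\begin{equation}\label{k12}
\sum_{i,j}([X_i,X_j]u)^2=k_1\sum_a(T_au)^2,\qquad \sum_a\int_\Om T_au\,T_aw\le k_2\|\mathcal Bu\|_2\|\nh w\|_2 .
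\end{equation}

In a general group take the family $T_{ij}=[X_i,X_j]$, $i<j$. Regard $\lambda$ as a two-form, and let $\Phi(\lambda,\xi)$ be the pair consisting of the contraction $\lambda\xi$ and the wedge product $\lambda\wedge\xi$. Then $|\Phi(\lambda,\xi)|=|\lambda||\xi|$. By \eqref{form}, the last sum of integrals in \eqref{k12} is $\sum_{i,j}\int X_iw\,X_j[X_i,X_j]u$. So \eqref{k12} holds with $k_1=2$, $k_2=1$.

In a group of Heisenberg type, $[X_i,X_j]=\sum_aJ^a_{ij}T_a$ for a basis $T_a$ of $V_2$, and $\Phi(\lambda,\xi)=\sum_a\lambda_aJ^a\xi$ has norm $|\lambda||\xi|$. Then $\sum_{i,j}J^a_{ij}J^b_{ij}=2n\delta_{ab}$, and $\sum_{i,j}J^a_{ij}X_iX_j=nT_a$. So \eqref{k12} holds with $k_1=2n$, $k_2=1/n$.

For $\eps>0$ the operator $L=-\sul-\eps S$ is elliptic, and its Dirichlet eigenfunctions belong to $C^\infty(\overline\Om)$. Let $u$ be a finite linear combination of them. Then $w=Lu$ also vanishes on $\p\Om$. Lemma \ref{L:reilly}(b) gives $\|\sul u\|_2\le\|Lu\|_2$, and also
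\[
P(u):=\sum_a\int_\Om T_au\,T_aw=\int_\Om Su\,(\sul u+\eps Su)\ge\|\mathcal Bu\|_2^2 .
\]
By \eqref{k12}, $P(u)\le k_2P(u)^{1/2}\|\nh w\|_2$, and therefore $P(u)\le k_2^2\int_\Om w\,Lw$. Apply this to $u(\tau)=e^{-\tau L}u$. It says that
\[
-\frac d{d\tau}\sum_a\|T_au(\tau)\|_2^2\ \le\ -k_2^2\,\frac d{d\tau}\|Lu(\tau)\|_2^2 .
\]
Integration over $0<\tau<\infty$ gives $\sum_a\|T_au\|_2^2\le k_2^2\|Lu\|_2^2$. With \eqref{k12} and Lemma \ref{L:reilly}(a), this is \eqref{kadlec} with $f=Lu$. By density, \eqref{kadlec} holds for $L^{-1}f$ and every $f\in L^2(\Om)$.

As $\eps\to0$, the functions $L^{-1}f$ are bounded in $S_0^1(\Om)$ and converge weakly to $Gf$. Lower semicontinuity proves \eqref{kadlec} for smooth $\Om$. A general bounded convex open set is an increasing union of smooth convex ones $\Om_k$. The solution in $\Om_k$ is the orthogonal projection of $Gf$ onto $S^1_0(\Om_k)$, and so it converges to $Gf$. Lower semicontinuity applies once more.
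\end{proof}

\section{\textbf{Optimality of the results}}\label{S:ex}

Let $\bG$ have step two, and fix $\lambda$ such that $\omega=\omega_\lambda$ has rank $2n$. In suitable orthonormal coordinates $x=(\xi,y,z)$, with $\xi,y\in\R^n$, we have $\omega=\sum_jb_j\,d\xi_j\wedge dy_j$ with $b_j>0$. Put $s=\lambda(t)-\frac12\sum_jb_j\xi_jy_j$. By \eqref{fields}, $|\nh s|^2=\sum_jb_j^2y_j^2$, and on functions of $(y,s)$
\begin{equation}\label{grushin}
\sul=\Delta_y+\Big(\sum_jb_j^2y_j^2\Big)\p_s^2 .
\end{equation}

\begin{proof}[\textbf{Optimality of the constants in Theorem \ref{T:convex}}]
The complex function $U=\exp(\mathrm is-\frac12\sum b_jy_j^2)$ satisfies
\[
\sul U=-\Big(\sum b_j\Big)U,\qquad \sum_{i,j}|[X_i,X_j]U|^2=2\Big(\sum b_j^2\Big)|U|^2 .
\]
Multiply it by $\chi\circ\delta_{1/R}$, where $\chi\in C_0^\infty(\bG)$ equals $1$ near $e$. The terms in which $\chi$ is differentiated have relative size $O(1/R)$ in $L^2$. So the best constant in \eqref{Gar} for $C_0^\infty(\bG)$ is at least $2\sum b_j^2/(\sum b_j)^2$. This equals $2/n$ when the $b_j$ coincide, as they do in both cases of the theorem. After a translation and a dilation the test functions are supported in $\Om$. The equality case of Lemma \ref{L:reilly}(a) gives the optimality of $1+\kappa$.
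\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:sharp}(i) and (ii)}]
Fix $T\in V_2$ with $\lambda(T)=1$. In each of three cases we construct a function $s=\lambda(t)-\psi(x)$ with $\psi(0)=0$, a function $a=a(x)\ge0$ with $a(0)=0$, and numbers $\alpha,k,M>0$. We require that $\int a^{-k}dx$ diverges on every neighborhood of $0$. We also construct a continuous function $v\ge0$ on $B_2$ such that
\begin{equation}\label{sub}
\begin{gathered}
v\ \text{ is smooth and subharmonic in }\{v>0\}\subset\{s+Ma^2>0\},\\
v\ge ca^\alpha\ \text{ on }\{s=0\}.
\end{gathered}
\end{equation}

Granting this, let $\Om$ be a bounded domain which coincides with $\{s+Ma^2>0\}$ in $B_2$, and is as regular as $s+Ma^2$. We claim that $u=G1$ satisfies
\begin{equation}\label{fail}
Tu\notin L^p(\Om)\qquad\text{if}\quad p(2-\alpha)>k+2 .
\end{equation}
Take $\eta>0$, and $0\le\chi\in C_0^\infty(B_2)$ with $\chi=1$ in $B_1$. Where $v>0$,
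\[
\sul(\chi^2v^{1+\eta})\ge\eta\chi^2v^{\eta-1}|\nh v|^2-C\chi v^\eta|\nh v|-Cv^{1+\eta}\ge-C .
\]
The maximum principle gives $u\ge cv^{1+\eta}$ in $\Om\cap B_1$. Near $e$, consider the segments in the direction $T$ on which $-Ma^2\le s\le0$. At one end $u=0$, and at the other $u\ge ca^{\alpha(1+\eta)}$. By H\"older's inequality, the integral of $|Tu|^p$ over such a segment is at least $ca^{2-p(2-\alpha(1+\eta))}$. For small $\eta$ this is not integrable in $x$, and \eqref{fail} follows. Since $T$ is a linear combination of commutators, $X^2u\notin L^p$.

\smallskip
\emph{Case 1: smooth boundary, $n=1$.} Normalize $b_1=1$, and take $s$ as in \eqref{grushin}, $a=|y|$ and $k=1$. Put $N=(s^2+y^4/4)^{1/2}$. For $y\ne0$, \eqref{grushin} gives
\[
\sul(N+s)^\gamma=\gamma(4\gamma-1)\frac{y^2}{2N}(N+s)^{\gamma-1},\qquad \sul N^\gamma=\gamma(2\gamma+1)\frac{y^2}{2N}N^{\gamma-1},
\]
and these formulas extend to $y=0$, $s>0$. Let $1/4<\gamma<1$. Since $N+s\le2N$, the function $v=((N+s)^\gamma-\eps N^\gamma)_+$ satisfies \eqref{sub} for small $\eps$ and large $M$, with $\alpha=2\gamma$. Letting $\gamma\downarrow1/4$ in \eqref{fail} covers every $p>2$.

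\smallskip
In the other two cases we shall have $0<\alpha<1$ and, in $B_2\cap\{a>0\}$,
\begin{equation}\label{data}
|\nh s|\le Ca,\qquad |\sul s|+|Da|+a|D^2a|\le C,\qquad \Delta a^\alpha\ge ca^{\alpha-2}.
\end{equation}
Then $N=(a^4+s^2)^{1/4}$ satisfies $|\sul N^\alpha|\le CN^{\alpha-2}\le Ca^{\alpha-2}$. So $v=(a^\alpha-\eps N^\alpha)_+$ satisfies \eqref{sub} for small $\eps$ and large $M$.

\smallskip
\emph{Case 2: smooth boundary, $n\ge2$.} Take $s$ as in \eqref{grushin}, $a=|y|$ and $k=n$. As $\Delta|y|^\alpha=\alpha(\alpha+n-2)|y|^{\alpha-2}$, \eqref{data} holds for every $0<\alpha<1$. Letting $\alpha\downarrow0$ covers every $p>1+n/2$. This completes the proof of (i), and of (ii) when $n\le2$.

\smallskip
\emph{Case 3: $C^{1,1}$ boundary, $n\ge3$.} We use a surface with a large characteristic set, a phenomenon discovered by Balogh \cite{Ba}. Let $0<\alpha<1$ and $\sigma=m-2-2\alpha$. Let $\mathcal C\subset[0,1]^m$ be the corner Cantor set of dimension $\sigma$. Its $j$-th generation consists of $2^{mj}$ cubes of side $\ell^j$, where $\ell=2^{-m/\sigma}<1/2$. For $x\in\mathcal C$ let $c_j(x)$ be the center of the cube of generation $j$ containing $x$, and put
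\[
\psi(x)=\frac12\sum_{j\ge0}\omega\big(c_j(x),c_{j+1}(x)-c_j(x)\big)+\text{const},\qquad\psi(0)=0 .
\]
If $j$ is the last generation in which $x,x'\in\mathcal C$ share a cube, then $|x-x'|$ is comparable to $\ell^j$. The terms of index at least $j$ add up to $\frac12\omega(c_j(x),x-c_j(x))+O(\ell^{2j})$, and likewise for $x'$. Hence
\[
\psi(x')-\psi(x)=\tfrac12\omega(x,x'-x)+O(|x-x'|^2).
\]
By Whitney's theorem \cite[Chapter VI]{St}, $\psi$ extends to a $C^{1,1}$ function on $\R^m$ which is smooth outside $\mathcal C$, with $\p_i\psi=\frac12\omega(x,e_i)$ on $\mathcal C$. Thus $s=\lambda(t)-\psi(x)$ satisfies $|\nh s|\le C\operatorname{dist}(x,\mathcal C)$.

Let $\mu$ be the natural measure on $\mathcal C$. We use the regularized distance of \cite{DFM},
\[
a=P^{-1/\alpha},\qquad P(x)=\int|x-x'|^{-\sigma-\alpha}d\mu(x').
\]
Balls of radius $r\le1$ centered on $\mathcal C$ have $\mu$-measure comparable to $r^\sigma$. So on bounded sets $a$ is comparable to $\operatorname{dist}(x,\mathcal C)$, and $|Da|+a|D^2a|\le C$. In particular $a^2$ is locally $C^{1,1}$. Since $\sigma+\alpha=m-2-\alpha$, we have $-\Delta P\ge ca^{-\alpha-2}$. Hence $\Delta a^\alpha\ge-P^{-2}\Delta P\ge ca^{\alpha-2}$, and \eqref{data} holds. We may take $k=m-\sigma=2+2\alpha$. Letting $\alpha\downarrow0$ in \eqref{fail} covers every $p>2$.
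\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:sharp}(iii)}]
Let $r\ge2$ be the step, let $t$ now denote one coordinate of the last layer, and put $a=(x_1^2+x_2^2)^{1/2}$. Take $\beta=2$ if $r\ge3$, and $\beta=1+\alpha$ if $r=2$. Let $\Om$ be a bounded domain, of class $C^\infty$ or $C^{1,\alpha}$ respectively, which coincides with $\{t+a^\beta>0\}$ near $e$. On a fixed bounded set and for large $R$, the dilate $\delta_R\Om$ is given by $a^\beta>-\eps^\beta t$, where $\eps^\beta=R^{\beta-r}\to0$.

Write $g=g'\exp(x_1e_1+x_2e_2)$, where $x_1(g')=x_2(g')=0$. Choose a cut-off function $\chi(g)=\chi_1(g')\chi_2(x_1,x_2)$, with $\chi_2=1$ near $0$. We take $\chi$ compactly supported in $\{-2<t<-1/2\}$, and equal to $1$ near a point where $t=-1$ and $a=0$. Then $(x_1X_1+x_2X_2)\chi=0$ for small $a$. The function
\[
u_\eps=\chi\,\log\frac{a^\beta}{\eps^\beta|t|}
\]
is smooth in the closure of $\delta_R\Om$ and vanishes on its boundary. Since $\sul\log a=0$, and $\langle\nh\chi,\nh\log a\rangle=0$ for small $a$, we have $|\sul u_\eps|\le C\log(1/\eps)$. Where $\chi=1$,
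\[
X_1^2u_\eps=\beta\,\frac{x_2^2-x_1^2}{a^4}+O(1),
\]
and so $\|X_1^2u_\eps\|_{L^p(\delta_R\Om)}\ge c\,\eps^{2/p-2}$ for small $\eps$. For $p>1$ the ratio $\|X^2u_\eps\|_p/\|\sul u_\eps\|_p$ tends to infinity. This ratio is invariant under dilations, so \eqref{CZ} fails in $\Om$.
\end{proof}

\end{document}
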